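\documentclass[10pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\hc}{h_{\mathrm{crit}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\PC}{PC}
\DeclareMathOperator{\dist}{dist}

\begin{document}

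\title[Multipliers and the critical height]{Multipliers and the critical height of endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the critical height of an endomorphism of $\bP^k$ is commensurable with the height of its multiplier spectrum. This determines, in every dimension, the largest Zariski open set on which the critical height is a moduli height.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The endomorphisms of $\bP^k$ of algebraic degree $d\ge2$ form an affine variety $\End^k_d$ defined over $\bQ$. Their conjugacy classes are the points of another affine variety $\cM^k_d$, see~\cite{levy}. We write $h$ for the logarithmic Weil height on an affine space, and $h_\cM$ for the height induced on $\cM^k_d$ by a fixed closed embedding.

A second height comes from the dynamics. The critical height $\hc(f)$ of a map $f$ defined over $\Qb$ is the canonical height~\cite{zhang} of its critical divisor. It is non-negative, and it vanishes when $f$ is postcritically finite, that is, when the forward orbit of the critical set is algebraic. One says that $\hc$ is a \emph{moduli height} on a subset $Z$ of $\cM^k_d$ if
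\[
C^{-1}h_\cM-C\le\hc\le C\,h_\cM+C\quad\text{on }Z(\Qb)
\]
for some $C>0$. For $k=1$, Silverman~\cite[Conjecture~6.29]{silverman} conjectured that this holds away from the flexible Latt\`es maps, and Ingram~\cite{ingram-crit} proved it. For $k\ge2$, Gauthier, Taflin and Vigny~\cite{GTV} proved that it holds on some non-empty Zariski open set, whose complement consists of subvarieties with vanishing bifurcation measure. They single out the characterization of this complement as one of the main questions of bifurcation theory in higher dimension. We answer it in terms of multipliers.

\medskip

For $r\ge1$, consider the monic polynomial
\[
\chi_r(f)=\prod_{f^r(p)=p}\det\bigl(X-D_pf^r\bigr),
\]
where fixed points are counted with multiplicity. Its roots are the \emph{multipliers of period $r$}, and its coefficients are regular functions on $\cM^k_d$ defined over $\bQ$, see~\cite{hutz}. By noetherianity of $\cM^k_d\times\cM^k_d$, there is an integer $r_0$ such that $\chi_1(f),\dots,\chi_{r_0}(f)$ determine all the $\chi_r(f)$. The coefficients of these $r_0$ polynomials define the \emph{multiplier spectrum} $\Lambda$, a morphism from $\cM^k_d$ to an affine space.

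\begin{Theorem}\label{thm:height}
For all $k\ge1$ and $d\ge2$, there exists $C>0$ such that
\[
C^{-1}h(\Lambda(f))-C\le\hc(f)\le C\,h(\Lambda(f))+C
\]
for every $f\in\End^k_d(\Qb)$.
\end{Theorem}

No map is excluded from this statement. The critical height can therefore fail to be a moduli height only where $\Lambda$ fails to have finite fibers. Let $\cS^k_d\subset\cM^k_d$ be the \emph{isospectral locus}, that is, the set of points which are not isolated in their fiber under $\Lambda$. It is Zariski closed, and it is the union of the algebraic curves along which all multipliers are constant. By a theorem of McMullen~\cite{mcmullen}, $\cS^1_d$ is the flexible Latt\`es locus.

Recall that a polynomial map of $\bA^k$ is regular if it extends to an endomorphism of $\bP^k$.

\begin{Corollary}\label{cor:moduli}
\begin{enumerate}
\item The critical height is a moduli height on $\cM^k_d\setminus\cS^k_d$. It is not a moduli height on any Zariski open set which meets $\cS^k_d$.
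\item For $k\ge2$, it is a moduli height on the set of regular polynomial maps whose restriction to the hyperplane at infinity lies outside $\cS^{k-1}_d$. For $k=2$, these are all the regular polynomial maps which are not flexible Latt\`es at infinity.
\item The postcritically finite maps in $\End^k_d$ that are defined over number fields of bounded degree have only finitely many multiplier spectra. Only finitely many of their conjugacy classes lie in $\cM^k_d\setminus\cS^k_d$ or in the set described in \textup{(2)}.
\end{enumerate}
\end{Corollary}

For $k=1$, statement (3) is due to Benedetto, Ingram, Jones and Levy~\cite{BIJL}. Ingram~\cite{ingram-poly} obtained height bounds for postcritically finite polynomial maps that act as the power map at infinity. By (1) and~\cite{GTV}, $\cS^k_d$ is a proper subvariety. We do not attempt to list its components when $k\ge2$.

\medskip

Theorem~\ref{thm:height} has a complex counterpart. Let $L(f)$ be the sum of the Lyapunov exponents of the equilibrium measure of a complex endomorphism $f$. In a holomorphic family, $L$ is a continuous plurisubharmonic (psh) function of the parameter. The current $T_{\mathrm{bif}}=dd^cL$ is the bifurcation current~\cite{BB}, and the family is called stable when it vanishes~\cite{BBD}.

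\begin{Theorem}\label{thm:bif}
Consider an algebraic family in $\End^k_d$, parametrized by a smooth connected complex quasi-projective variety $Z$, and let $p\ge1$. Then $T_{\mathrm{bif}}^{\,p}\neq0$ if and only if $p\le\dim\Lambda(Z)$.
\end{Theorem}

In particular, the bifurcation measure $T_{\mathrm{bif}}^{\dim Z}$ vanishes exactly when $Z$ is covered by isospectral curves. Its non-vanishing was proved in~\cite{GTV}, by means of blenders, for the whole moduli space and for the moduli space of regular polynomial maps of the plane. The case $p=1$ says that all multipliers are constant in a stable algebraic family, whether or not the cycles are repelling.

\medskip

Our starting point is the dichotomy in Favre's paper~\cite[Theorem~1]{favre}, which builds on his work with Rivera-Letelier~\cite{FRL}; see also Luo~\cite{luo}. In a degenerating family of rational maps, no multiplier has a pole unless the non-Archimedean Lyapunov exponent is positive, that is, unless $L(f_t)$ grows like $\log|t|^{-1}$. The same paper converts statements about poles along arcs into global properties of the multiplier map. We apply this principle to heights. For this we need it in every dimension, and with estimates that are uniform over all degenerations.

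Choose a lift $F$ of $f$ to $\bC^{k+1}$ with resultant $1$, let $\|F\|$ be the largest modulus of its coefficients, and set $T(f)=1+\log^+\|F\|$. This quantity measures how degenerate $f$ is.

\begin{Theorem}\label{thm:lip}
There exists $C=C(k,d)$ such that, for all $f\in\End^k_d(\bC)$ and all $n\ge1$,
\[
\log\sup_{\bP^k}\|Df^n\|\le C\bigl(T(f)+n\,d^{3kn}L(f)\bigr).
\]
\end{Theorem}

The trivial bound is $CnT(f)$. What matters here is that the coefficient of $T(f)$ does not depend on $n$.

The one-dimensional arguments use the tree structure of the Berkovich line, and we proceed differently. The Birkhoff sums of $\log|\Jac f|$ have mean $nL(f)$, and their negative part has mean $O(T(f))$. When $L(f)$ is small compared to $T(f)$, they thus have little room to fluctuate. Burkholder's martingale inequality makes this quantitative, and pluripotential theory turns the resulting estimate in measure into a pointwise one.

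Theorem~\ref{thm:lip} implies an inequality between absolute values of polynomials in the coefficients of $F$. This inequality says that a certain divisor at infinity is effective, so it passes to heights. To deduce Theorem~\ref{thm:height}, we also show that $\hc$ is constant along isospectral curves. We do not know the answer to the corresponding local question.

\begin{Question}
Is $\log^+\|\Lambda\|\le C\,L$ on $\End^k_d(\bC)$ for some constant $C$?
\end{Question}

The plan of bounding the height of the multipliers by the critical height plus a small multiple of the naive height is Ingram's~\cite{ingram-crit}, and it was refined in~\cite{GOV}. Both papers rely on the fact that an attracting cycle in dimension one attracts one of finitely many critical points. The martingale decomposition that we use is Gordin's~\cite{gordin}. The idea that the logarithm of the derivative is a coboundary when the Lyapunov exponent is extremal goes back to Zdunik~\cite{zdunik}, and it appears in non-Archimedean form in~\cite{FRL}. For the growth of $L$ in degenerating families we refer to~\cite{favre-hybrid}, for the link between bifurcation measures and heights to~\cite{YZ,GTV}, and for the current state of stability theory to~\cite{BJX}.

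\section{Lyapunov exponent and expansion of the iterates}

In this section $C$ and $c$ denote positive constants that depend only on $k$ and $d$, and that may change from line to line. We abbreviate
\[
T=T(f),\qquad L=L(f),\qquad B_n=T+n\,d^{3kn}L.
\]

\subsection{Potential theory}
The background can be found in~\cite{DS}. Let $\cX$ be the space of homogeneous polynomial maps $F$ of $\bA^{k+1}$ of degree $d$ with $\Res F=1$. It is a smooth affine variety over $\bQ$, and it maps onto $\End^k_d$. For some $M$, each $\Res(F)Z_i^M$ is a combination of the components of $F$ whose coefficients are integer polynomials in $F$ and $Z$. Hence
\begin{equation}\label{eq:null}
\bigl|\log\|F(Z)\|-d\log\|Z\|\bigr|\le CT.
\end{equation}
The Green function $G=\lim d^{-n}\log\|F^n\|$ is continuous and psh on $\bC^{k+1}\setminus\{0\}$, and $G\circ F=dG$. The function $g=G-\log\|\cdot\|$ descends to $\bP^k$, and $|g|\le CT$ by~\eqref{eq:null}.

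Let $\omega$ be the Fubini--Study form, normalized by $\int\omega^k=1$. Set $\Theta=\omega+dd^cg$. The equilibrium measure $\mu=\Theta^k$ is invariant, satisfies $f^*\mu=d^k\mu$, and integrates quasi-psh functions. Norms of differentials and Jacobians are computed with $\omega$, and $\|Df\|\le e^{CT}$ by~\eqref{eq:null}. Distances and balls refer to the chordal distance, which is at most $1$. By Briend and Duval~\cite{BD1},
\[
L=\int\log|\Jac f|\,d\mu\ge\frac k2\log d.
\]
In particular $n\le CB_n$.

We say that $u\colon\bP^k\to[-\infty,\infty)$ has \emph{weight} $a\ge0$ if $u+aG$ is psh and not identically $-\infty$ on $\bC^{k+1}\setminus\{0\}$. It then has every larger weight as well. Counting preimages with multiplicity, put
\[
Au(z)=d^{-k}\sum_{f(y)=z}u(y),\qquad M_nu(z)=\max_{f^n(y)=z}u(y).
\]
We have $\int Au\,d\mu=\int u\,d\mu$ and $\sup M_nu=\sup u$.

\begin{lem}\label{lem:pot}
Suppose that $u$ has weight $a$.
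\begin{enumerate}
\item The functions $A^nu$ and $M_nu$ have weight $ad^{-n}$.
\item The integral of $\sup u-u$ against each of $\mu$ and $\omega^k$ is at most $CaT$.
\item The mean of $\sup u-u$ over a ball of radius $r\le\frac12$ is at most $Ca(T+\log r^{-1})$.
\end{enumerate}
\end{lem}
In (3), we use Lebesgue measure in a unitary affine chart centered at the center of the ball.

\begin{proof}
The mean and the maximum of the psh function $u+aG$ over the fibers of the finite map $F^n$ are psh. They are equal to $A^nu+ad^{-n}G$ and $M_nu+ad^{-n}G$. This gives (1).

The function $u+ag$ is $a\omega$-psh and differs from $u$ by at most $CaT$. The set of $\omega$-psh functions with supremum $0$ is bounded in $L^1(\omega^k)$, which gives (2) for $\omega^k$. Next,
\[
\int u\,(\Theta^k-\omega^k)=\sum_{i=0}^{k-1}\int g\;dd^cu\wedge\Theta^i\wedge\omega^{k-1-i}.
\]
Since $dd^cu=(dd^cu+a\Theta)-a\Theta$ is a difference of positive closed currents of mass $a$, the right-hand side has modulus at most $2ka\sup|g|$. This gives (2) for $\mu$.

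Finally, in the affine chart, $u+ag+\frac a2\log(1+\|z\|^2)$ is psh and grows at most like $a\log\|z\|$. Its mean over $\{\|z\|<r\}$ is thus a convex function of $\log r$ with slope at most $a$. Statement (3) follows from this and from (2) applied on the unit ball.
\end{proof}

\subsection{The Jacobian of the iterates}
Let $\kappa=(k+1)(d-1)$ be the degree of $\det DF$. We define three functions on $\bP^k$:
\begin{gather*}
\varphi=\log|\det DF|-\kappa G-\log d,\qquad \varphi_n=\sum_{j=0}^{n-1}\varphi\circ f^j,\\
\psi_n=\log\|F^n\wedge DF^n\|-(2d^n-1)G.
\end{gather*}
The last norm is the operator norm of $\xi\mapsto F^n(Z)\wedge DF^n(Z)\xi$. These functions have weights $\kappa$, $(k+1)d^n$ and $2d^n$ respectively. The formulas
\[
|\Jac f^n|=\frac{|\det DF^n(Z)|\,\|Z\|^{k+1}}{d^n\,\|F^n(Z)\|^{k+1}},\qquad
\|Df^n\|=\frac{\|F^n\wedge DF^n\|\,\|Z\|}{\|F^n(Z)\|^2}
\]
can be rewritten as
\[
\log|\Jac f^n|=\varphi_n+(k+1)(g\circ f^n-g),\qquad \log\|Df^n\|=\psi_n+2g\circ f^n-g.
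\]
Therefore $\int\varphi\,d\mu=L$, and for all $n$ we have
\begin{equation}\label{eq:compare}
\varphi_n=\log|\Jac f^n|+O(T),\qquad \psi_n=\log\|Df^n\|+O(T),
\end{equation}
with implied constants depending only on $k$ and $d$.

Let $\sigma_n$ be the smallest singular value of $Df^n$. Diagonalizing $f^{n*}\omega$ with respect to $\omega$, we get $\sigma_n^{-2}(f^{n*}\omega)^k\le k\,\omega\wedge(f^{n*}\omega)^{k-1}$. Integration yields the classical area estimate (compare~\cite{BD2})
\begin{equation}\label{eq:area}
\int A^n(\sigma_n^{-2})\,\omega^k\le k\,d^{-n}.
\end{equation}

\begin{lem}\label{lem:L1}
For all $n\ge1$, we have $\int|\varphi_n|\,d\mu\le nL+CT$.
\end{lem}
\begin{proof}
As $\int\varphi_n\,d\mu=nL$, we must bound the integral of $\varphi_n^-=\max\{\varphi_n,0\}-\varphi_n$. By~\eqref{eq:compare},
\[
\varphi_n^-\le k\log^+\sigma_n^{-1}+CT\le k\sigma_n^{-2}+CT,
\]
so~\eqref{eq:area} gives $\int A^n\varphi_n^-\,\omega^k\le CT$. By Lemma~\ref{lem:pot}~(1), $A^n\varphi_n^-$ is a difference of two functions of weight $k+1$. By Lemma~\ref{lem:pot}~(2), its integrals against $\omega^k$ and $\mu$ differ by at most $CT$. Thus $\int\varphi_n^-\,d\mu=\int A^n\varphi_n^-\,d\mu\le CT$.
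\end{proof}

\begin{lem}\label{lem:jac}
If $w$ has weight $k+1$, then
\[
\sup\,(\log\|Df^n\|+w)\le\sup\,(\varphi_n+w)+C(T+n).
\]
\end{lem}
\begin{proof}
Set $u=\psi_n+w$, so that $M_nu$ has weight $k+3$. By Lemma~\ref{lem:pot}~(2) and Markov's inequality, $M_nu\ge\sup u-CT$ on a set of volume at least $\frac34$. By~\eqref{eq:area}, the set of points all of whose preimages under $f^n$ satisfy $\sigma_n^{-2}\le4kd^{kn}$ also has volume at least $\frac34$. These two sets meet. We obtain a point $y$ with $u(y)\ge\sup u-CT$ and $\sigma_n(y)\ge e^{-Cn}$. We conclude using $|\Jac f^n|\ge\sigma_n^{k-1}\|Df^n\|$ at $y$, together with~\eqref{eq:compare}.
\end{proof}

\subsection{A martingale estimate}
For $j\ge1$, set $v_j=A^j\varphi-L$. This function has weight $\kappa d^{-j}$ and zero mean for $\mu$. By Lemma~\ref{lem:pot}~(2),
\begin{equation}\label{eq:vj}
0\le\sup v_j\le Cd^{-j}T.
\end{equation}
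The partial sums of $\sum(v_j-\sup v_j)$ decrease, and their $\mu$-integrals are bounded. Hence $V=\sum_{j\ge1}v_j$ is a function of weight $k+1$ with zero mean, and
\[
V\le CT,\qquad\int|V|\,d\mu\le CT.
\]
Since $AV=V-v_1$, the function $m=\varphi-L+V-V\circ f$ satisfies $Am=0$ in $L^1(\mu)$. Its Birkhoff sums
\[
m_n=\varphi_n-nL+V-V\circ f^n
\]
then satisfy $A^nm_n=0$, and Lemma~\ref{lem:L1} gives
\begin{equation}\label{eq:mL1}
\int|m_n|\,d\mu\le2nL+CT.
\end{equation}

We shall use Burkholder's inequality~\cite[Theorem~3.1]{burkholder}. For any finite sequence $(\xi_i)$ of integrable martingale differences on a probability space, and any $s>0$,
\[
s\cdot\mathrm{Prob}\Bigl\{\bigl(\textstyle\sum_i\xi_i^2\bigr)^{1/2}\ge s\Bigr\}\le3\,\Bigl\|\sum_i\xi_i\Bigr\|_{L^1}.
\]

\begin{lem}\label{lem:mart}
If $\mu\{m_n\ge a\}\ge p>0$, then $a\le C(T+np^{-3}L)$.
\end{lem}
\begin{proof}
We may assume $a>0$. Set $N=\lceil p^{-3}\rceil$, and $\xi_i=m_n\circ f^{ni}$ for $0\le i<N$. Let $\mathcal B$ be the Borel $\sigma$-algebra. The conditional expectation of a function $u$ with respect to $f^{-j}\mathcal B$ is $(A^ju)\circ f^j$. So $\xi_i$ is $f^{-ni}\mathcal B$-measurable, and its conditional expectation with respect to $f^{-n(i+1)}\mathcal B$ is zero. Thus $\xi_{N-1},\dots,\xi_0$ is a sequence of martingale differences, whose sum is $m_{nN}$.

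The number of indices $i$ such that $\xi_i\ge a$ is at most $N$, and its mean is at least $pN$ by invariance of $\mu$. It is therefore at least $pN/2$ on a set of measure at least $p/2$. Burkholder's inequality and~\eqref{eq:mL1} give
\[
a\sqrt{\frac{pN}2}\cdot\frac p2\le3\,(2nNL+CT).
\]
The left-hand side is at least $a/\sqrt8$, and $N\le2p^{-3}$.
\end{proof}

\begin{prop}\label{prop:V}
We have $\log\|Df^n\|+V\le CB_n$ at every point of $\bP^k$.
\end{prop}
\begin{proof}
Set $u=\varphi_n+V$, so that $M_nu$ has weight $2k+2$. By Lemma~\ref{lem:pot}~(2), we have $M_nu\ge\sup u-CT$ on a set of $\mu$-measure at least $\frac12$. Every point of this set has a preimage under $f^n$ in $E=\{u\ge\sup u-CT\}$. It follows that
\[
\mu(E)=\int A^n\mathbf 1_E\,d\mu\ge\tfrac12d^{-kn}.
\]
Almost everywhere on $E$ we have $m_n=u-nL-V\circ f^n\ge\sup u-nL-CT$. Lemma~\ref{lem:mart} now gives $\sup u\le CB_n$. Apply Lemma~\ref{lem:jac} with $w=V$.
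\end{proof}

\subsection{The postcritical set}
The function $V$ has poles along the whole postcritical set, which may be dense. We remove it from Proposition~\ref{prop:V} in two steps.

Put $\delta=d^{k+1}$. For a homogeneous polynomial $Q$, its norm
\[
N_FQ(Z)=\prod_{F(Y)=Z}Q(Y)
\]
is a product of $\delta$ factors, and is a homogeneous polynomial of degree $d^k\deg Q$. Set $P_0=\det DF$ and $P_{j+1}=N_FP_j$. Then $P_j$ is a non-zero polynomial of degree $\kappa d^{kj}$, and its zero set is $f^j(\Crit f)$. Its coefficients are regular functions on $\cX$ defined over $\bQ$, because $(F,Y)\mapsto(F,F(Y))$ is finite and flat. From the definitions,
\begin{equation}\label{eq:Pj}
v_j=\delta^{-j}\log|P_j|-\kappa d^{-j}G-\log d-L.
\end{equation}
Let $\|P_j\|$ be the largest modulus of the coefficients of $P_j$. It differs from the maximum of $|P_j|$ on the unit sphere by a factor at most $e^{C\deg P_j}$. So~\eqref{eq:vj} and~\eqref{eq:Pj} imply
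\begin{equation}\label{eq:Lapprox}
\bigl|L+\log d-\delta^{-j}\log\|P_j\|\bigr|\le Cd^{-j}T.
\end{equation}

For $\ell\ge1$, write $\PC_\ell=\bigcup_{j=1}^\ell f^j(\Crit f)$ and $\rho=\dist(\cdot,\PC_\ell)$.

\begin{prop}\label{prop:rho}
There exists an integer $\ell$, depending only on $k$ and $d$, such that
\[
\rho^{2k+2}\,\|Df^n\|\le e^{CB_n}\quad\text{on }\bP^k.
\]
\end{prop}
\begin{proof}
In this proof the constants do not depend on $\ell$, which is chosen at the end.

Let $P$ be a homogeneous polynomial whose maximal modulus on the unit sphere is $1$. For a unit vector $Z$ over $z\in\bP^k$, we have $|P(Z)|\ge\dist(z,\{P=0\})^{\deg P}$. To see this, factor $P$ into linear forms on a plane containing $Z$ and a point where the maximum is attained. By~\eqref{eq:vj} and~\eqref{eq:Pj}, we get $v_j\ge\kappa d^{-j}\log\rho-Cd^{-j}T$ for $j\le\ell$. So $V_\ell=v_1+\dots+v_\ell$ satisfies
\begin{equation}\label{eq:Vl}
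V_\ell\ge(k+1)\log\rho-CT.
\end{equation}
The remainder $V-V_\ell$ has weight $(k+1)d^{-\ell}$. Its supremum is non-negative, since its $\mu$-mean is zero.

Let $y$ be a point where $\rho^{2k+2}\|Df^n\|$ is maximal, and set $R=\|Df^n(y)\|$. We may suppose that the maximum is at least $1$, so that $R\ge1/\rho(y)\ge1$. Let $U$ be the ball of center $y$ and radius $c/R$, with $c\le\frac12$. On $U$ we have $\rho\ge\rho(y)/2$, hence $\|Df^n\|\le2^{2k+2}R$. If $c$ is small enough, $f^n(U)$ lies in a ball of radius $\frac12$. Reading $f^n$ in affine charts, we see that $\log\|Df^n\|$ differs on $U$ by at most $C$ from a psh function.

We now apply the submean inequality on $U$, then Proposition~\ref{prop:V}, then~\eqref{eq:Vl} and Lemma~\ref{lem:pot}~(3) for $V-V_\ell$. This gives
\[
\log R\le CB_n-\operatorname{mean}_UV\le CB_n-(k+1)\log\rho(y)+C_1d^{-\ell}\log R,
\]
with $C_1=C_1(k,d)$. Choose $\ell$ such that $C_1d^{-\ell}\le\frac12$. Then $\log R+(2k+2)\log\rho(y)\le CB_n$.
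\end{proof}

We fix this value of $\ell$ from now on. To deal with points close to $\PC_\ell$, we use the following form of \L ojasiewicz's inequality, see~\cite[Proposition~2.6.2 and Theorem~2.6.6]{BCR}. If $\alpha$ and $\beta$ are continuous semialgebraic functions on $\cX(\bC)\times(\bP^k)^s$, and $\beta$ vanishes wherever $\alpha$ does, then
\begin{equation}\label{eq:loj}
|\beta|^q\le e^{C'T}|\alpha|
\end{equation}
for some constants $q\ge1$ and $C'$ that depend only on $\alpha$ and $\beta$. It applies to the functions below, because $\PC_\ell$ and $f^{-j}(z)$ depend continuously on $f$ and $z$ in the Hausdorff distance.

The next lemma is a uniform version of the usual description of the exceptional set, compare~\cite{BD2,DS}.

\begin{lem}\label{lem:exc}
There exists an integer $N=N(k,d)$ with the following property. If $|\Jac f^N(x)|\ge1$, then there are $j\in\{0,\dots,N\}$ and $x'\in f^{-j}(x)$ with $\rho(x')\ge e^{-CT}$.
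\end{lem}
\begin{proof}
The map $\Phi(F,x)=(F,f(x))$ of $\cX\times\bP^k$ is finite, flat and surjective, hence Zariski open. The sets
\[
\cE_N=\{(F,x):\ f^{-j}(x)\subset\PC_\ell(f)\text{ for }0\le j\le N\}
\]
are thus Zariski closed. They decrease, so they are all equal to some $\cE$ for large $N$, and $\Phi^{-1}(\cE)\subset\cE$. The sequence $\Phi^{-j}(\cE)$ is stationary too. By surjectivity, $\Phi^{-1}(\cE)=\cE$.

Fix $F$. The fiber of $\cE$ over $F$ is a proper algebraic subset of $\bP^k$ which is totally invariant, so $f$ permutes its irreducible components. Let $Y$ be one of them, and let $f^r$ be an iterate fixing all of them. A general point of $Y$ has all its preimages under $f^r$ in $Y$, and there are $d^{r\dim Y}<d^{rk}$ of these. One of them is therefore critical for $f^r$. As $f^r$ is finite and $Y$ is irreducible, we get $Y\subset\Crit f^r$.

So $\cE$ is the increasing union of its closed subsets $\cE\cap\{\Jac f^r=0\}$. Since $\bC$ is uncountable, it is equal to one of them. Choose $N$ such that $\cE_N=\cE$ and $\Jac f^N$ vanishes on $\cE$. Then apply~\eqref{eq:loj} to
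\[
\alpha(F,x)=\max_{0\le j\le N}\ \max_{f^j(x')=x}\rho(x'),\qquad\beta(F,x)=|\Jac f^N(x)|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lip}}
Let $N$ be given by Lemma~\ref{lem:exc}. Another application of~\eqref{eq:loj} gives $q=q(k,d)$ such that
\begin{equation}\label{eq:open}
\dist(x',f^{-j}(z))^q\le e^{CT}\dist(f^j(x'),z)
\end{equation}
for all $x',z\in\bP^k$ and all $j\le N$.

Suppose first that $|\Jac f^N(x)|\ge1$, and take $j$ and $x'$ as in Lemma~\ref{lem:exc}. Note that $B_{n+j}\le CB_n$. By Proposition~\ref{prop:rho}, we have $\|Df^{n+j}\|\le e^{CB_n}$ on the ball of center $x'$ and radius $\rho(x')/2$. So there is a ball $U'$ of center $x'$ and radius $r=e^{-CB_n}$ whose image under $f^{n+j}$ lies in a ball of radius $\frac12$. By~\eqref{eq:open}, $f^j(U')$ contains the ball $U$ of center $x$ and radius $e^{-CT}r^q$. Thus $f^n(U)$ lies in a ball of radius $\frac12$, and Cauchy's inequality gives
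\begin{equation}\label{eq:good}
\|Df^n(x)\|\le e^{CB_n}\quad\text{for all }n\ge1.
\end{equation}

Now let $x$ be arbitrary. Let $i\ge0$ be the least integer such that $|\Jac f^N(f^{iN}(x))|\ge1$ or $(i+1)N>n$. Each of the first $i$ blocks of $N$ iterates has Jacobian smaller than $1$, so
\[
|\Jac f^n(x)|\le|\Jac f^{n-iN}(f^{iN}(x))|.
\]
The right-hand side is at most $e^{CB_n}$. This follows from~\eqref{eq:good} in the first case, and from $\|Df\|\le e^{CT}$ in the second. Hence $\sup\varphi_n\le CB_n$ by~\eqref{eq:compare}, and Lemma~\ref{lem:jac} with $w=0$ yields the theorem. \qed

\section{Multipliers in complex families}

\subsection{The multiplier spectrum and the Lyapunov exponent}
Let $\la$ be a multiplier of period $r$. Then $|\la|^n\le\sup\|Df^{rn}\|\le(\sup\|Df^n\|)^r$. By Theorem~\ref{thm:lip}, for every $n\ge1$,
\begin{equation}\label{eq:mult}
\frac1r\log^+|\la|\le C\Bigl(\frac{T(f)}n+d^{3kn}L(f)\Bigr).
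\end{equation}
The coordinates of $\Lambda$ are symmetric functions of a fixed number of multipliers, and $L$ is bounded below by a positive constant. Taking $n$ large, we obtain:

\begin{thm}\label{thm:local}
For every $\eps>0$ there exists $C_\eps>0$ such that
\[
\log^+\|\Lambda\|\le\eps\,T+C_\eps L\quad\text{on }\End^k_d(\bC).
\]
\end{thm}

In the other direction, $L$ is determined by $\Lambda$. Indeed $f^r$ has $(1+o(1))d^{kr}$ fixed points counted with multiplicity, and all but $o(d^{kr})$ of them are repelling and lie in the support of $\mu$, see~\cite{BD1}. Berteloot, Dupont and Molino~\cite{BDM} proved that the mean of $\frac1r\log|\Jac f^r|$ over the latter points tends to $L(f)$. As every multiplier of period $r$ satisfies $\log^+|\la|=O(r)$, this gives
\begin{equation}\label{eq:BDM}
L(f)=\lim_{r\to\infty}\frac1{r\,d^{kr}}\sum_{\chi_r(f)(\la)=0}\log^+|\la|,
\end{equation}
where roots are counted with multiplicity.

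\begin{prop}\label{prop:dichotomy}
Let $\{f_t\}$ be a holomorphic family in $\End^k_d$ over the punctured unit disk, whose coefficients are meromorphic at $0$. Exactly one of the following holds.
\begin{enumerate}
\item There is a constant $K$ such that $|\la|\le K^r$ for every $r$, every $0<|t|\le\frac12$, and every multiplier $\la$ of period $r$ of $f_t$.
\item We have $\liminf_{t\to0}L(f_t)/\log|t|^{-1}>0$, and a coefficient of some $\chi_r(f_t)$ has a pole at $0$.
\end{enumerate}
\end{prop}
This is the form that the dichotomy of~\cite{favre,FRL} takes here. It is not used below, and unlike~\cite{favre} it says nothing about the proportion of cycles that blow up.

\begin{proof}
Suppose that no $\chi_r(f_t)$ has a pole. The largest modulus of the roots of $\chi_r(f_t)$ is then subharmonic on the disk, and (1) holds with $K=\sup_{|t|=1/2}\sup\|Df_t\|$. Otherwise some multiplier is at least $|t|^{-a}$ near $0$, with $a>0$. Since $T(f_t)=O(\log|t|^{-1})$, inequality~\eqref{eq:mult} with $n$ large gives (2).
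\end{proof}

\subsection{Proof of Theorem~\ref{thm:bif}}
Here the constants depend on the family. Let $\overline Y$ be the Zariski closure of $\Lambda(Z)$ in the affine space, and let $e=\dim\overline Y$. We can find a polynomial $Q$ such that $Y=\overline Y\setminus\{Q=0\}$ is non-empty and smooth, and has the two following properties.
\begin{itemize}
\item A dense Zariski open set $Z_0\subset Z$ is mapped onto $Y$ by $\Lambda$, submersively.
\item There is a locally closed subvariety $Y'\subset\cX$ such that $\Lambda\colon Y'\to Y$ is finite and surjective.
\end{itemize}
By~\eqref{eq:BDM}, we have $L=L_Y\circ\Lambda$ on $Z_0$ and on $Y'$, for some function $L_Y$ on $Y$. The first property shows that $L_Y$ is continuous and psh. As $L$ is continuous, $T_{\mathrm{bif}}^{\,p}$ puts no mass on $Z\setminus Z_0$. Hence $T_{\mathrm{bif}}^{\,p}=0$ for $p>e$, and it remains to prove that $(dd^cL_Y)^e\ne0$ when $e\ge1$.

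The function $\tau(y)=1+\log^+\|y\|+\log^+|Q(y)^{-1}|$ is an exhaustion of $Y$. The coefficients of $F\in Y'$ are integral over the ring of regular functions on $Y$, so $T\le C\,\tau\circ\Lambda$ on $Y'$. Using $\log^+|Q^{-1}|=\log^+|Q|-\log|Q|$ and Theorem~\ref{thm:local}, we get
\[
\tau\le C(1+\log^+\|y\|)-\log|Q|\le C\eps\,\tau+C'_\eps L_Y-\log|Q|,
\]
where $C$ does not depend on $\eps$. For small $\eps$, the function $u=C'_\eps L_Y-\log|Q|$ is therefore a continuous psh exhaustion of the Stein manifold $Y$.

Suppose that $(dd^cu)^e=0$. For $s>\min u$, the comparison principle on the relatively compact open set $\{u<s\}$ gives $u\ge s$ on this set, which is absurd. Since $\log|Q|$ is pluriharmonic on $Y$, we conclude that $(dd^cL_Y)^e\ne0$. \qed

\subsection{Polynomial maps}
Let $k\ge2$, and let $f$ be a regular polynomial map of $\bC^k$. Write $f_\infty$ for its restriction to the hyperplane at infinity, and $G_f=\lim d^{-n}\log^+\|f^n\|$. Bedford and Jonsson~\cite{BJ} proved that
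\begin{equation}\label{eq:BJ}
L(f)=\log d+L(f_\infty)+\int_{\bC^k}G_f\,[\det Df=0]\wedge(dd^cG_f)^{k-1}.
\end{equation}

\begin{lem}\label{lem:poly}
Let $\{f_t\}$ be a meromorphic family of regular polynomial maps over the punctured disk, such that $f_t(0)=0$ and the homogeneous part $H$ of degree $d$ does not depend on $t$. If some coefficient of $f_t$ has a pole at $0$, then $L(f_t)\to\infty$ as $t\to0$.
\end{lem}
\begin{proof}
After a base change, there is an integer $a\ge1$ such that $\tilde f_t(x)=t^{ad}f_t(t^{-a}x)$ converges to a map $\tilde f\neq H$. This map fixes $0$, and its part of degree $d$ is $H$.

We claim that the image of some component $Y$ of the critical set of $\tilde f$ is not a cone with vertex $0$. Otherwise the radial vector field is tangent to the set of critical values. At a general critical point, $\tilde f$ has the local form $(x_1^s,x_2,\dots,x_k)$, so the pull-back $\xi=(D\tilde f)^{-1}\tilde f$ of the radial field is holomorphic there. Hence $\xi$ is polynomial. Comparing terms of top degree in $D\tilde f\cdot\xi=\tilde f$, we find $\xi=(x-b)/d$ for some $b\in\bC^k$. By Euler's identity $\tilde f=H(x-b)$, and $\tilde f(0)=0$ forces $b=0$. This contradicts $\tilde f\ne H$.

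The map $x\mapsto[\tilde f(x)]$ from $Y$ to $\bP^{k-1}$ is thus dominant. Let $\widehat G=\lim d^{-n}\log\|H^n\|$. The current $(dd^c\widehat G)^{k-1}$ is the pull-back to $\bC^k\setminus\{0\}$ of the equilibrium measure of the map at infinity, which does not charge proper algebraic sets. So there is a ball $U\Subset\{\tilde f\neq0\}$ on which $[Y]\wedge(dd^c(\widehat G\circ\tilde f))^{k-1}$ has positive mass.

There is a constant $K$ such that $|G_{f_t}(y)-\log\|y\||\le K$ whenever $t$ is small and $\|y\|\ge K|t|^{-a}$. For each $n\ge1$, the maps $t^{ad^n}f_t^n(t^{-a}x)$ converge to $H^{n-1}\circ\tilde f$. Using $G_{f_t}=d^{-n}G_{f_t}\circ f_t^n$, and letting first $t\to0$ and then $n\to\infty$, we obtain
\[
G_{f_t}(t^{-a}x)-a\log|t|^{-1}\longrightarrow d^{-1}\,\widehat G(\tilde f(x))
\]
uniformly on $U$. The critical divisors of $\tilde f_t$ converge to that of $\tilde f$. It follows that the measure in~\eqref{eq:BJ} gives to $t^{-a}U$ a mass that is bounded away from $0$ for small $t$. The function $G_{f_t}$ is non-negative everywhere, and tends to infinity on $t^{-a}U$. The lemma now follows from~\eqref{eq:BJ}.
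\end{proof}

Let $\mathcal P\subset\cM^k_d$ be the constructible set of classes of regular polynomial maps $f$ with $f_\infty\notin\cS^{k-1}_d$. For $k=2$, and under further assumptions on $f_\infty$, a statement close to the next one is proved in~\cite{GTV}.

\begin{prop}\label{prop:poly}
The restriction of $\Lambda$ to $\mathcal P$ has finite fibers.
\end{prop}
\begin{proof}
Otherwise there is a family of such polynomial maps over an irreducible algebraic curve, with constant spectrum and non-constant image in $\cM^k_d$. The multipliers of $f_\infty$ are among those of $f$, so they are constant. As $f_\infty\notin\cS^{k-1}_d$, the conjugacy class of $f_\infty$ is constant.

Replace the curve by one that dominates it, and conjugate by an algebraic family of affine maps. We may then assume that $0$ is fixed and that the part of degree $d$ is constant. By~\eqref{eq:BDM}, $L$ is constant. By Lemma~\ref{lem:poly}, the coefficients have no pole on the smooth compactification of the curve. They are thus constant, a contradiction.
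\end{proof}

\section{The critical height}

\subsection{Local heights}
Fix an embedding $\Qb\subset\bC$. For a place $v$ of a number field, let $\|\cdot\|_v$ be the maximum of the absolute values of the coordinates or coefficients. With the usual weights $n_v$, the affine and projective heights are $h(x)=\sum n_v\log^+\|x\|_v$ and $h([x])=\sum n_v\log\|x\|_v$. For $F\in\cX(\bC_v)$, set $T_v=\log^+\|F\|_v$ if $v$ is finite, and $T_v=1+\log^+\|F\|_v$ otherwise.

Estimates of the following type are due to Ingram~\cite{ingram-div}. We include the short proof.

\begin{lem}\label{lem:norm}
For a non-zero homogeneous polynomial $Q$ of degree $q$,
\[
\bigl|\log\|N_FQ\|_v-\delta\log\|Q\|_v\bigr|\le C(k,d)\,q\,T_v.
\]
\end{lem}
\begin{proof}
Inequality~\eqref{eq:null} holds at $v$ with $T_v$ in place of $T$. So the preimage under $F$ of the unit polydisk lies in the polydisk of radius $e^{CT_v}$. This gives the upper bound for $\log\|N_FQ\|_v$.

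Write $R=N_FQ$ and $R\circ F=QQ'$. Taking norms, we get $N_FQ'=R^{\delta-1}$. By the lemmas of Gauss and Gelfond, $\log\|\cdot\|_v$ is additive on these products up to $O(qT_v)$. The upper bound applied to $Q'$ then gives
\[
(\delta-1)\log\|R\|_v\le\delta\log\|Q'\|_v+O(qT_v)\le\delta\log\|R\|_v-\delta\log\|Q\|_v+O(qT_v),
\]
which is the lower bound.
\end{proof}

As $\deg P_j=\kappa d^{kj}$, the limit $\ell_v(F)=\lim\delta^{-j}\log\|P_j\|_v$ exists, and for all $j\ge0$
\begin{equation}\label{eq:lv}
\bigl|\ell_v(F)-\delta^{-j}\log\|P_j\|_v\bigr|\le Cd^{-j}T_v.
\end{equation}
The divisor of $P_j$ is $d^j$ times the push-forward of the critical divisor by $f^j$. The height of a hypersurface agrees with the height of its equation up to a bounded multiple of the degree. So Tate's limit formula for the canonical height reads
\[
\hc(f)=\lim_{j\to\infty}\delta^{-j}h([P_j])=\sum_vn_v\,\ell_v(F),
\]
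see~\cite{zhang,ingram-div}. Other normalizations of $\hc$ are within constant factors of this one, which does not affect our statements. Summing~\eqref{eq:lv} over all places, we get
\begin{equation}\label{eq:hcrit}
\bigl|\hc(f)-\delta^{-j}h([P_j])\bigr|\le Cd^{-j}(h(F)+1).
\end{equation}
In particular, $\hc(f)\le C(h(F)+1)$.

\subsection{From complex estimates to heights}

\begin{lem}\label{lem:transfer}
Let $u_i\colon\cX\to\bA^{a_i}\setminus\{0\}$ be finitely many morphisms defined over $\Qb$, and let $c_i\in\bQ$. If $\sum c_i\log\|u_i\|$ is bounded above on $\cX(\bC)$, then $\sum c_i\,h([u_i])$ is bounded above on $\cX(\Qb)$.
\end{lem}
\begin{proof}
We may assume that the $c_i$ are integers. Choose a normal projective compactification of $\cX$ over $\Qb$ on which all the maps $[u_i]$ are morphisms. The coordinates of $u_i$ generate an invertible sheaf $\mathcal O(D_i)$ of rational functions. It is isomorphic to $[u_i]^*\mathcal O(1)$, and $D_i$ is supported outside $\cX$.

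Let $E$ be a prime divisor of the boundary, with local equation $s$ at a general complex point. Near that point,
\[
\log\|u_i\|=\operatorname{ord}_E(D_i)\log|s|^{-1}+O(1).
\]
The hypothesis thus implies that $-\sum c_iD_i$ is effective. A height attached to an effective divisor is bounded below outside its support.
\end{proof}

\begin{prop}\label{prop:global}
For every $\eps>0$ there exists $K_\eps>0$ such that, for all $F\in\cX(\Qb)$,
\[
h(\Lambda(f))\le3\eps\,h(F)+K_\eps(\hc(f)+1).
\]
\end{prop}
\begin{proof}
We may take $\eps$ and the constant $C_\eps$ of Theorem~\ref{thm:local} to be rational. Fix $j\ge1$ such that $C_\eps Cd^{-j}\le\eps$, where $C$ is the larger of the constants in~\eqref{eq:Lapprox} and~\eqref{eq:hcrit}. Theorem~\ref{thm:local} and~\eqref{eq:Lapprox} give
\[
\log^+\|\Lambda\|\le2\eps\log^+\|F\|+C_\eps\delta^{-j}\log\|P_j\|+O(1)\quad\text{on }\cX(\bC).
\]
Apply Lemma~\ref{lem:transfer} to the morphisms $(1,\Lambda)$, $(1,F)$ and $P_j$. We obtain
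\[
h(\Lambda(f))\le2\eps\,h(F)+C_\eps\delta^{-j}h([P_j])+O(1)\quad\text{on }\cX(\Qb),
\]
and we conclude with~\eqref{eq:hcrit}.
\end{proof}

\subsection{Isospectral curves}

\begin{prop}\label{prop:constant}
The critical height is constant on the algebraic points of each connected component of each fiber of $\Lambda$ in $\cX$.
\end{prop}
\begin{proof}
Two such points are joined by a chain of curves that are defined over $\Qb$ and lie in the fiber. So consider a smooth connected affine curve $\Gamma$ over $\Qb$, and a morphism $\Gamma\to\cX$ along which $\Lambda$ is constant. We prove that each $\ell_v$ is constant on $\Gamma(\Qb)$.

By~\eqref{eq:BDM}, $L$ is constant on $\Gamma(\bC)$. By~\eqref{eq:Lapprox}, there are integers $e_j=O(d^{-j}\delta^j)$ that bound the orders of the poles of the coefficients of $P_j$ at the punctures of $\Gamma$.

Let $x\neq y$ be points of $\Gamma(\Qb)$, and let $\overline\Gamma$ be the smooth compactification of $\Gamma$. Since $\overline\Gamma\setminus\{x\}$ is affine, it carries a regular function $w$ which vanishes at the punctures of $\Gamma$ and satisfies $w(y)=1$. This function defines a finite map to $\bA^1$, and the coefficients of $w^{e_j}P_j$ are regular on $\overline\Gamma\setminus\{x\}$. Take a place $v$ of a number field over which these data are defined, and a large $R\in|\bC_v^*|$. The maximum principle, complex or non-Archimedean, gives
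\[
\|P_j(y)\|_v\le R^{e_j}\sup_{|w|_v=R}\|P_j\|_v.
\]
The set $\{|w|_v=R\}$ shrinks to $x$ as $R\to\infty$. By~\eqref{eq:lv}, the functions $\delta^{-j}\log\|P_j\|_v$ converge uniformly near $x$, so $\ell_v$ is continuous there. Take logarithms, divide by $\delta^j$, and let $j\to\infty$. We get $\ell_v(y)\le\sup_{|w|_v=R}\ell_v$, hence $\ell_v(y)\le\ell_v(x)$. Equality follows by symmetry.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:height} and Corollary~\ref{cor:moduli}}
We use a standard fact. If a polynomial map $u$ has finite fibers on a constructible subset $W$ of an affine space, both defined over $\Qb$, then
\begin{equation}\label{eq:finite}
h\le C(h\circ u+1)\quad\text{on }W(\Qb).
\end{equation}
Indeed, we may assume that $W$ is irreducible and locally closed. Each coordinate is then a root of a polynomial whose coefficients are polynomials in $u$, and whose leading coefficient does not vanish identically on $W$. This proves~\eqref{eq:finite} on a dense open set, and one concludes by induction on the dimension.

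Next, there is a constructible set $W\subset\cX$ defined over $\Qb$ which meets every connected component of every fiber of $\Lambda$, and on which $\Lambda$ has finite fibers. To build it, take an irreducible subvariety $Y$ of the target. Pick a closed point in each irreducible component of the geometric generic fiber over $Y$, and spread these points out. Over a dense open subset of $Y$, the resulting subvariety is finite and meets every irreducible component of every fiber. Then use noetherian induction on the target.

Let $F\in\cX(\Qb)$, and choose $F'\in W(\Qb)$ in the same connected component of the same fiber. The induced maps $f$ and $f'$ have the same spectrum. By Proposition~\ref{prop:constant}, they have the same critical height. By~\eqref{eq:finite}, we have $h(F')\le C_0(h(\Lambda(f))+1)$, where $C_0$ depends only on $W$. On the one hand, this gives
\[
\hc(f)=\hc(f')\le C(h(F')+1)\le C'(h(\Lambda(f))+1).
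\]
On the other hand, Proposition~\ref{prop:global} applied to $F'$ with $\eps=1/(6C_0)$ gives
\[
h(\Lambda(f))\le\tfrac12\bigl(h(\Lambda(f))+1\bigr)+K_\eps(\hc(f)+1).
\]
This proves Theorem~\ref{thm:height}.

\bigskip

We turn to Corollary~\ref{cor:moduli}. Since $\Lambda$ is a morphism, $h\circ\Lambda\le C(h_\cM+1)$ everywhere. By Theorem~\ref{thm:height} and~\eqref{eq:finite}, $\hc$ is therefore a moduli height on every constructible set defined over $\Qb$ on which $\Lambda$ has finite fibers. This applies to $\cM^k_d\setminus\cS^k_d$, because a fiber has finitely many isolated points. It also applies to $\mathcal P$, by Proposition~\ref{prop:poly}.

Suppose now that a Zariski open set $U$ meets $\cS^k_d$. As $\cS^k_d$ is defined over $\bQ$, the intersection contains an algebraic point. This point lies on an irreducible curve defined over $\Qb$ along which $\Lambda$ is constant, and all but finitely many points of the curve are in $U$. On these points $\hc$ is bounded by Theorem~\ref{thm:height}, whereas $h_\cM$ is unbounded. This completes the proof of (1) and (2).

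Finally, a postcritically finite map has critical height zero, so its spectrum has bounded height by Theorem~\ref{thm:height}. The spectrum is defined over any field of definition of the map. Statement (3) follows from Northcott's theorem, and from the finiteness of the fibers of $\Lambda$ on the two sets above. \qed

\end{document}
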